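# Approximate chaos of a Markov operator and sharp stability of the Borell and Bakry–Ledoux inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a diffusion operator of curvature 1, we prove that a set with deficit $\delta$ in the Bakry–Ledoux isoperimetric inequality is within $C\sqrt\delta$ of a level set of an approximate chaos of order one. The constant is independent of the space and of its dimension. The exponent $1/2$ is optimal, whereas the bound of Mai and Ohta has exponent below $1/9$. For uniformly log-concave measures on $\mathbb R^n$, the level set may be taken to be a half-space. The same conclusions hold for the two-set noise stability inequality of Borell. In Gaussian space, this gives the optimal exponent in the robustness theorem of Mossel and Neeman, and the logarithm-free two-sided estimate conjectured by Eldan.

## 1. Introduction

Bakry and Ledoux [2] showed that the Gaussian isoperimetric inequality is a consequence of curvature alone. In the simplest setting, let $d\mu=e^{-V}dx$ be a probability measure on $\mathbb R^n$ with $\operatorname{Hess}V\ge \mathrm{Id}$. Write $\gamma$, $\varphi$, $\Phi$ for the standard Gaussian measure, density and distribution function, and set $I=\varphi\circ\Phi^{-1}$. Then every Borel set $A$ satisfies
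$$\mu^+(A)\ge I(\mu(A)),\tag{1}$$
where $\mu^+$ is the lower outer Minkowski content.

A companion of (1) is the noise stability inequality, due to Borell [6] in the Gaussian case (see [16] under curvature). Let $(P_t)$ be the diffusion semigroup of $\mu$. Let $\Lambda_r(\alpha,\beta)=\mathbb P(X\le\Phi^{-1}(\alpha),\,Y\le\Phi^{-1}(\beta))$, where $X,Y$ are jointly normal and standard with correlation $r$. For $t>0$ and $[0,1]$-valued functions $f,g$ with means $\alpha,\beta$,
$$\delta_t(f,g):=\Lambda_{e^{-t}}(\alpha,\beta)-\int fP_tg\,d\mu\ \ge 0.\tag{2}$$
In Gaussian space, half-spaces give equality in (1), and nested half-spaces give equality in (2).

Much work has been devoted to the sets that nearly achieve equality. For Gaussian isoperimetry, Cianchi, Fusco, Maggi and Pratelli [8] proved that a set with deficit $\delta$ is within $C\sqrt\delta$ of a half-space, with $C$ depending on the dimension. After the dimension-free estimates of [18, 10], Barchiesi, Brancolini and Julin [3] obtained this optimal rate with a dimension-free constant.

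For (2) in Gaussian space, Mossel and Neeman [19] proved stability with an exponent smaller than $1/4$ and depending on $t$, and raised the question of the optimal one. For a single set, Eldan [10] reached the exponent $1/2$ up to a logarithm, and conjectured a two-sided estimate without logarithm. Heilman [12] treats this conjecture for sets of measure $1/2$, and a modification of it for other measures.

Less is known under curvature, where no linear functions are available. Mai and Ohta [17] used the needle decomposition of Klartag [13] to show that, if $\mu(A)\neq1/2$, a set with deficit $\delta$ in (1) is within $C\delta^{(1-\varepsilon)/(9-3\varepsilon)}$ of a level set of the guiding function of the decomposition. This is the best bound known to us. It leaves open whether the Gaussian rate $\sqrt\delta$ persists.

The purpose of this work is to settle these questions. We prove that
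$$\mu\big(A\,\triangle\,\{F>x\}\big)\le C\,\big(\mu^+(A)-I(\mu(A))\big)^{1/2}\tag{3}$$
and that
$$\int|f-1_{\{F>x\}}|\,d\mu+\int|g-1_{\{F>y\}}|\,d\mu\le C\,\delta_t(f,g)^{1/2}\tag{4}$$
for suitable $x,y$ and a function $F$ with spectrum in $[1,3/2]$. The constants depend only on $t$ and on the means. On $\mathbb R^n$, the function $F$ may instead be chosen linear. In (3) it may also be chosen to be the guiding function.

The framework is a complete connected Riemannian manifold $M$ with a smooth probability measure $d\mu=e^{-V}d\mathrm{vol}$ such that $\mathrm{Ric}+\operatorname{Hess}V\ge1$. The operator $\mathrm L=\Delta-\nabla V\cdot\nabla$ has semigroup $(P_t)$, carré du champ $\Gamma(u)=|\nabla u|^2$ and iterated gradient $\Gamma_2(u)=\frac12\mathrm L\Gamma(u)-\Gamma(u,\mathrm Lu)$. By Bochner's formula,
$$Q(u):=\Gamma_2(u)-\Gamma(u)\ge|\operatorname{Hess}u|_{HS}^2 .\tag{5}$$

The method has points in common with Ledoux's analysis [15] of the fourth moment theorem, from which we take the notion of chaos and a form of Stein's lemma. There, the fourth moment defect of an eigenfunction $F$ with eigenvalue $\lambda$ is written as a weighted integral of $\Gamma(F)-\lambda$. A chaos condition on the iterated gradients and the position of the spectrum then force $\Gamma(F)$ to be nearly constant. Stein's method, as in [20], shows that $F$ is nearly Gaussian. At order one and eigenvalue 1, the chaos condition reads $Q(F)=0$.

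Here the deficit (2) is analogous to the fourth moment defect. No eigenfunction is given in advance, and its role is played by a multiple $u_s$ of $\Phi^{-1}(P_sf)$. The deficit controls a weighted integral of $1-\Gamma(u_s)$, and through it one of $Q(u_s)$. Running $f$ and $g$ at different times shows in addition that the gradient of $u_s$ hardly depends on $s$, which produces an approximate eigenfunction. The weights are removed without loss by working in $\mathrm L^{3/2}$ rather than $\mathrm L^2$.

Section 2 treats approximate eigenfunctions, and Section 3 contains the $\Gamma$-calculus. The main results are stated in Section 4. Section 5 compares the various deficits, and Section 6 completes the proofs. The last section deals with guiding functions. We work in the smooth setting and do not optimize the dependence of the constants on $t$ and on the means.

Throughout, $\|\cdot\|$ without index is the norm of $\mathrm L^{3/2}(\mu)$, and
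$$\sigma_s=(1-e^{-2s})^{1/2},\qquad k_s=e^{-s}/\sigma_s .$$
Thus $\sigma_s'=k_s^2\sigma_s$ and $k_s'=-(1+k_s^2)k_s$.

We use the following classical consequences of (5), for which see [1, 2]. The spectrum of $-\mathrm L$ lies in $\{0\}\cup[1,\infty)$, and
$$\mu\big(|G-\textstyle\int G\,d\mu|\ge x\big)\le2e^{-x^2/2}\quad\text{if }\Gamma(G)\le1,\tag{6}$$
$$|\nabla P_sG|\le e^{-s}P_s|\nabla G|,\tag{7}$$
$$\|P_sG\|_{p'}\le\|G\|_p\quad\text{if }1<p\le p'\le1+e^{2s}(p-1),\tag{8}$$
$$|\nabla P_sf|\le k_sI(P_sf)\quad\text{if }0\le f\le1.\tag{9}$$
Finally, (1) implies Cheeger's inequality. Hence, with a universal constant,
$$\|G-\textstyle\int G\,d\mu\|\le C\|\nabla G\|.\tag{10}$$

## 2. Stein's method for approximate eigenfunctions

In this section, constants are universal, and $U$ is a smooth function in the $\mathrm L^2$-domain of $\mathrm L$ such that
$$\int U\,d\mu=0,\qquad\Gamma(U)\le1,\qquad\|\mathrm LU+U\|\le\varepsilon,\qquad\|1-\Gamma(U)\|\le\varepsilon.\tag{11}$$
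Set $R=\mathrm LU+U$. The first statement is a variant of [15, Proposition 1]. Related uses of Stein's method under curvature appear in [4, 9].

**Proposition 1.** *For every Borel set $B\subset\mathbb R$, $\ |\mu(U\in B)-\gamma(B)|\le4\varepsilon$.*

*Proof.* It suffices to consider a continuous test function $\zeta:\mathbb R\to[0,1]$. The Stein equation $\psi'-x\psi=\zeta-\int\zeta\,d\gamma$ has a solution with $|\psi|\le2$ and $|\psi'|\le2$. Integration by parts gives
$$\int[\psi'(U)-U\psi(U)]\,d\mu=\int\psi'(U)(1-\Gamma(U))\,d\mu-\int\psi(U)R\,d\mu ,$$
and the claim follows. ∎

Two close functions need not have comparably close level sets. The next statement shows that nothing is lost if their gradients are close.

**Proposition 2.** *Let $G\in W^{1,2}(\mu)$ have mean zero. For every $x\in\mathbb R$,*
$$\mu\big(\{G>x\}\triangle\{U>x\}\big)\le C\big(\varepsilon+\|\nabla(G-U)\|\big).$$

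*Proof.* Let $S$ be the symmetric difference and $E=G-U$. Set
$$Z=\min\big(1,|(U-x)_+-(G-x)_+|\big),$$
so that $0\le Z\le\min(1,|E|)$.

Almost everywhere on $S$, the gradient of $Z$ is $\nabla U$, $\nabla G$ or $0$, and it is one of the first two where $|E|<1$. Almost everywhere outside $S$, we have $|\nabla Z|\le|\nabla E|$. Since $\Gamma(U)\le 1$, it follows that
$$\Gamma(Z,U)\ge1_{S\cap\{|E|<1\}}-(1-\Gamma(U))-|\nabla E| .$$
On the other hand,
$$\int\Gamma(Z,U)\,d\mu=\int Z(U-R)\,d\mu\le\|E\|\,\|U\|_3+\varepsilon .$$
Here $\|U\|_3\le C$ by (6). Moreover $\mu(|E|\ge1)\le\|E\|\le C\|\nabla E\|$ by (10). The conclusion follows. ∎

Let $\mathcal H$ be the spectral subspace of $-\mathrm L$ for the interval $[1,3/2]$, and $\Pi$ the orthogonal projection onto it. For the Ornstein–Uhlenbeck operator, $\mathcal H$ consists of the linear functions. The next proof uses hypercontractivity as in Meyer's multiplier theorem.

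**Proposition 3.** *The function $F=\Pi U$ satisfies $\|\mathrm LF+F\|_2+\|\nabla(F-U)\|\le C\varepsilon$.*

*Proof.* By (8), $\|P_1R\|_2\le\varepsilon$. Hence $\|\mathrm LF+F\|_2=\|\Pi R\|_2\le e^{3/2}\varepsilon$.

The function $R'=R-\Pi R$ has spectrum in $(3/2,\infty)$. Using contractivity for $s\le1$ and the spectral theorem for $s\ge1$, we obtain
$$\|P_sR'\|\le C\varepsilon e^{-3s/2},\qquad U-F=-\int_0^\infty e^sP_sR'\,ds .$$

We next bound the gradient of the semigroup. For bounded $G$, apply (9) to the level sets of $G$. Since $I(y)\le Cy^{3/4}$, Markov's inequality gives
$$|\nabla P_sG|\le Ck_s\int_0^\infty\big(P_s1_{\{|G|>y\}}\big)^{3/4}dy\le Ck_s\big(P_s|G|^{3/2}\big)^{2/3}.$$
By density, $\|\nabla P_sG\|\le Ck_s\|G\|$ for all $G\in\mathrm L^2$. Writing $P_s=P_{s/2}P_{s/2}$, we conclude that
$$\|\nabla(U-F)\|\le C\varepsilon\int_0^\infty e^sk_{s/2}\,e^{-3s/4}ds\le C\varepsilon .\qquad∎$$

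## 3. The deficit and the iterated gradient

Let $f,g$ take values in a compact subset of $(0,1)$, with means $\alpha,\beta$. For $s>0$, set
$$h_s=\Phi^{-1}(P_sf),\quad j_s=\Phi^{-1}(P_sg),\quad u_s=\frac{h_s}{k_s},\quad v_s=\frac{j_s}{k_s},\quad q_s=1-\Gamma(u_s).$$
By (9), $u_s$ and $v_s$ are 1-Lipschitz, so that $0\le q_s\le1$. They are smooth and bounded, belong to the domain of $\mathrm L$, and are $C^1$ in $s$ with values in $\mathrm L^2$. This justifies the integrations by parts below. Write
$$\varphi_r(x,y)=\frac1{2\pi\sqrt{1-r^2}}\exp\Big(-\frac{(x+y)^2}{4(1+r)}-\frac{(x-y)^2}{4(1-r)}\Big).\tag{12}$$

Interpolation along the semigroup with the function $\Lambda_r$, for fixed $r$, is due to Mossel and Neeman [19]. In the following lemma, $r$ varies and the two functions are run at different times. The case $f=g$, $\theta=0$ is a semigroup counterpart of Eldan's stochastic representation [10].

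**Lemma 4.** *Let $|\theta|<t/2$. For $s\ge t/2$, set $a=s+\theta$, $b=s-\theta$ and $r=(e^{-t}-e^{-2s})/(\sigma_a\sigma_b)$. Then $0\le r<1$ and*
$$\begin{aligned}\delta_t(f,g)=\int_{t/2}^\infty k_ak_b\int\varphi_r(h_a,j_b)\Big[&\Gamma(u_a-v_b)+\frac{1-e^{-t-2\theta}}{\sigma_a^2}\big(1-\Gamma(u_a)\big)\\&+\frac{1-e^{-t+2\theta}}{\sigma_b^2}\big(1-\Gamma(v_b)\big)\Big]d\mu\,ds .\end{aligned}\tag{13}$$

*Proof.* Direct computation gives $r'=2k_ak_b-r(k_a^2+k_b^2)$ and
$$k_ak_b-rk_a^2=k_ak_b\frac{1-e^{-t-2\theta}}{\sigma_a^2},\qquad k_ak_b-rk_b^2=k_ak_b\frac{1-e^{-t+2\theta}}{\sigma_b^2}.$$
Both quantities are positive, so that $r<1$.

Consider $\Psi(s)=\int\Lambda_r(P_af,P_bg)\,d\mu$. Then $\Psi(t/2)=\int fP_tg\,d\mu$ and $\Psi(\infty)=\Lambda_{e^{-t}}(\alpha,\beta)$. At the point $(\Phi(x),\Phi(y))$, with $\varphi_r=\varphi_r(x,y)$,
$$\partial_r\Lambda_r=\varphi_r,\quad\partial_{11}\Lambda_r=-\frac{r\varphi_r}{\varphi(x)^2},\quad\partial_{22}\Lambda_r=-\frac{r\varphi_r}{\varphi(y)^2},\quad\partial_{12}\Lambda_r=\frac{\varphi_r}{\varphi(x)\varphi(y)}.$$
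Integration by parts therefore yields
$$\Psi'(s)=\int\varphi_r(h_a,j_b)\big[r'+rk_a^2\Gamma(u_a)+rk_b^2\Gamma(v_b)-2k_ak_b\Gamma(u_a,v_b)\big]d\mu .$$
Substitute $-2\Gamma(u_a,v_b)=\Gamma(u_a-v_b)-\Gamma(u_a)-\Gamma(v_b)$ and integrate in $s$. ∎

All the terms in (13) are nonnegative, so that (2) follows by approximation.

The next lemma brings in the form $Q$. It is a version of the computation behind (9) in [2]. The use of such second order remainders goes back to Carlen and Kerce [7] and to [18].

**Lemma 5.** *For $s>0$,*
$$\partial_su_s=\mathrm Lu_s+u_s+k_sh_sq_s,\tag{14}$$
*and for $0<T<a$,*
$$\sigma_a\varphi(h_a)q_a\ge2\int_T^a\sigma_sP_{a-s}\big(\varphi(h_s)Q(u_s)\big)\,ds .\tag{15}$$

*Proof.* We omit the index $s$. The chain rule gives $\partial_sh=\mathrm Lh-h\Gamma(h)$, which is (14). By the definition of $\Gamma_2$, it follows that
$$(\partial_s-\mathrm L)q=2Q(u)-2k^2q\Gamma(u)-2k^2u\Gamma(u,q).$$
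Moreover,
$$(\partial_s-\mathrm L)\varphi(h)=k^2\varphi(h)\Gamma(u),\qquad\Gamma(\varphi(h),q)=-k^2u\varphi(h)\Gamma(u,q).$$
Combining these identities,
$$(\partial_s-\mathrm L)\big(\sigma\varphi(h)q\big)=\sigma\varphi(h)\big[2Q(u)+k^2q^2\big].$$
Since $\sigma\varphi(h)q\ge0$, the maximum principle on an exhaustion of $M$ by relatively compact domains gives (15). ∎

## 4. Approximate chaos and near extremal sets

In the terminology of [15], an eigenfunction $F$ with eigenvalue 1 is a chaos of order one if $Q(F)=0$. Its carré du champ is then constant. We need the following quantitative version.

**Definition 6.** A smooth function $U$ in the domain of $\mathrm L$ is an *$\varepsilon$-chaos of order one* if it satisfies (11) and $\|Q(U)^{1/2}\|\le\varepsilon$.

Set $x_\alpha=\Phi^{-1}(1-\alpha)$. The following theorem is the main result.

**Theorem 7.** *Let $t>0$ and $\alpha,\beta\in(0,1)$. There is a constant $C=C(t,\alpha,\beta)$ with the following property. If $f,g:M\to[0,1]$ have means $\alpha,\beta$ and $\delta_t(f,g)\le\delta$ for some $\delta>0$, then there is a $C\sqrt\delta$-chaos $U$ of order one such that*
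$$\int|f-1_{\{U>x_\alpha\}}|\,d\mu+\int|g-1_{\{U>x_\beta\}}|\,d\mu\le C\sqrt\delta .\tag{16}$$

**Corollary 8.** *After increasing $C$, the function $U$ in (16) may be replaced by either of the following.*

1. *A function $F\in\mathcal H$ with $\|\mathrm LF+F\|_2+\big\||\nabla F|-1\big\|\le C\sqrt\delta$.*
2. *If $M=\mathbb R^n$, a function $\langle e,x-\bar x\rangle$, where $|e|=1$ and $\bar x$ is the barycenter of $\mu$.*

**Theorem 9.** *Let $\mu(A)=\alpha\in(0,1)$ and $\mu^+(A)\le I(\alpha)+\delta$ for some $\delta>0$. With $C=C(\alpha)$, there is a $C\sqrt\delta$-chaos $U$ of order one such that*
$$\mu\big(A\triangle\{U>x_\alpha\}\big)\le C\sqrt\delta .$$
*The function $U$ may be replaced as in Corollary 8.*

The exponent $1/2$ cannot be improved. In the Gaussian plane, take $A=\{x_1>c+\eta\cos x_2\}$, with $c$ chosen so that the measure is $\alpha$. Its isoperimetric deficit is $O(\eta^2)$, and so is $\delta_t(1_A,1_{\{x_1>x_\beta\}})$. Its distance to the family of half-planes is of order $\eta$.

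The last statement is the logarithm-free form of Eldan's two-sided estimate, for sets of any measure.

**Theorem 10.** *Let $\mu$ be the standard Gaussian measure on $\mathbb R^n$, and let $\mu(A)=\alpha\in(0,1)$. Let $H$ be the half-space of measure $\alpha$ whose inner normal has the direction of $\int_Ax\,d\mu$ (any direction if this vector vanishes). Set $\eta_t=\int(1_H-1_A)P_t1_H\,d\mu$. Then*
$$c(t,\alpha)\,\eta_t\le\delta_t(1_A,1_A)\le2\eta_t$$
*for some $c(t,\alpha)>0$ independent of $n$.*

## 5. Comparison of deficits

We keep the notation of Section 3 and set $\rho=e^{-t}$. In this section and the next, the positive constants $c,C$ depend only on $t,\alpha,\beta$.

The function $h_s$ is $k_s$-Lipschitz and $\int\Phi(h_s)\,d\mu=\alpha$. By the spectral gap, $|\Phi(\int h_s\,d\mu)-\alpha|\le k_s$, and similarly for $j_s$. Let $K=1+(1-\rho)^{-1}$. Since $k_s\to0$, (6) provides $T_0=T_0(t,\alpha,\beta)\ge t$ such that, for $s\ge T_0$, we have $k_s\le1$ and
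$$\Big|\int h_s\,d\mu\Big|+\Big|\int j_s\,d\mu\Big|+\int\big(e^{12Kh_s^2}+e^{12Kj_s^2}\big)d\mu\le C .\tag{17}$$
We also take $T_0$ so large that $\rho/2\le r\le(1+\rho)/2$ in Lemma 4 whenever $a,b\ge T_0$.

For such $a,b$, the weight $w_{a,b}=e^{-K(h_a^2+j_b^2)}$ satisfies, by (12) and (17),
$$(1+h_a^2)\,w_{a,b}\le2\pi\varphi_r(h_a,j_b),\qquad\int w_{a,b}^{-6}\,d\mu\le C.\tag{18}$$
Weights will be removed with Hölder's inequality: for $X\ge0$ and $w>0$,
$$\|X^{1/2}\|^2\le\Big(\int w^{-3}d\mu\Big)^{1/3}\int wX\,d\mu .\tag{19}$$

The first lemma shows that the deficit of the pair controls linearly the deficit of each function at large times.

**Lemma 11.** *There is $T=T(t,\alpha,\beta)\ge T_0$ such that, for all $S\ge T$,*
$$\delta_S(f,f)+\delta_S(g,g)\le C\,\delta_t(f,g).$$

*Proof.* By symmetry, it suffices to treat $f$. Write $\delta=\delta_t(f,g)$, and choose $T\ge2T_0+4$ with $e^{-T}\le\rho/4$.

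Apply (13) with $\theta=0$ to both deficits. In the formula for $\delta_S(f,f)$, the correlation is at most $e^{-S}\le\rho/4$. Hence, with $\kappa=(1+\rho/4)^{-1}\ge4/5$,
$$\delta_S(f,f)\le C\int_{S/2}^\infty k_s^2\int e^{-\kappa h_s^2}q_s\,d\mu\,ds,\qquad\int_{T_0}^\infty k_s^2\int\varphi_r(h_s,j_s)q_s\,d\mu\,ds\le C\delta .$$
It is therefore enough to prove that, for $s\ge T_0+2$,
$$\int e^{-\kappa h_s^2}q_s\,d\mu\le C\int\varphi_r(h_s,j_s)q_s\,d\mu+C\delta .\tag{20}$$

By (13), (18) and (19), there is $s_0\in[T_0,T_0+1]$ with $\|\nabla(h_{s_0}-j_{s_0})\|\le C\sqrt\delta$. Set
$$m=1+\Big|\int(h_{s_0}-j_{s_0})\,d\mu\Big|\le C,\qquad B=\{|h_{s_0}-j_{s_0}|>m\}.$$
By (10) and Markov's inequality, $\mu(B)\le C\delta^{3/4}$.

For either sign, $\Phi(\pm j_{s_0})\le\Phi(\pm h_{s_0}+m)+1_B$. The map $y\mapsto\Phi(\Phi^{-1}(y)+m)$ is concave. Applying $P_{s-s_0}$ and Jensen's inequality, we get
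$$\Phi(\pm j_s)\le\Phi(\pm h_s+m)+z,\qquad z=P_{s-s_0}1_B .$$

On the set $\{|h_s-j_s|>m+1\}$, this implies $z\ge\varphi(|h_s|+m+1)$. Since $\kappa\ge4/5>3/4$, we have $e^{-\kappa h_s^2}\le Cz^{3/2}$ there. As $s-s_0\ge1$, (8) applies with $p=9/8$ and $p'=3/2$, and gives
$$\int z^{3/2}d\mu\le\mu(B)^{4/3}\le C\delta .$$

On the complementary set, (12) gives
$$\varphi_r(h_s,j_s)\ge c\exp\Big(-\frac{(|h_s|+m+1)^2}{1+\rho/2}\Big)\ge c\,e^{-\kappa h_s^2}.$$
Since $q_s\le1$, the two estimates prove (20). ∎

The second lemma reduces isoperimetry to noise stability, by a semigroup argument of the type introduced in [14].

**Lemma 12.** *For every Borel set $A$, $\ \delta_t(1_A,1_A)\le\sigma_{t/2}\big(\mu^+(A)-I(\mu(A))\big)$.*

*Proof.* We may assume that $\alpha=\mu(A)\in(0,1)$. Let $f=(1-\eta)1_A+\eta\alpha$ with $0<\eta<1$, and set $D(s)=\int I(P_sf)\,d\mu$.

By (7) and Lipschitz approximation of $1_A$, we have $\int|\nabla P_sf|\,d\mu\le e^{-s}\mu^+(A)$. Hence
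$$D'(s)=k_s^2\int\varphi(h_s)\Gamma(u_s)\,d\mu\le k_s\int|\nabla P_sf|\,d\mu\le\sigma_s'\,\mu^+(A),$$
so that $D(s)\le D(0)+\sigma_s\mu^+(A)$. The formula for $D'$ also gives
$$(D/\sigma)'=-\frac{k_s^2}{\sigma_s}\int\varphi(h_s)q_s\,d\mu .$$

In (13) with $\theta=0$, we have $1-r=\sigma_{t/2}^2/\sigma_s^2$, and by (12), $2(1-r)\varphi_r(x,x)\le\sqrt{1-r}\,\varphi(x)$. Therefore
$$\delta_t(f,f)\le\sigma_{t/2}\int_{t/2}^\infty\frac{k_s^2}{\sigma_s}\int\varphi(h_s)q_s\,d\mu\,ds=D(t/2)-\sigma_{t/2}I(\alpha).$$
The right-hand side is at most $D(0)+\sigma_{t/2}(\mu^+(A)-I(\alpha))$, and $D(0)\to0$ as $\eta\to0$. ∎

## 6. Proofs of Theorems 7, 9 and 10

*Proof of Theorem 7.* If $\delta\ge1$, take $U=0$. Otherwise, replace $f$ and $g$ by $(1-\delta)f+\delta\alpha$ and $(1-\delta)g+\delta\beta$. This preserves the means, changes each function by at most $\delta$, and changes the deficit by at most $2\delta$. We may thus use Sections 3 and 5. Let $T$ be as in Lemma 11, and set $J=[T,T+t/2]$. A tilde denotes subtraction of the mean.

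*Step 1: the approximate eigenfunction.* Integrate (13) over $|\theta|\le t/4$. By (18),
$$\iint_{J^2}\int w_{a,b}\big[\Gamma(u_a-v_b)+(1+h_a^2)q_a\big]d\mu\,da\,db\le C\delta .\tag{21}$$
By (19), the Cauchy–Schwarz inequality and the bound $q_a\le q_a^{1/2}$,
$$\iint_{J^2}\Big(\|\nabla(u_a-v_b)\|+\|(1+|h_a|)q_a\|\Big)da\,db\le C\sqrt\delta .\tag{22}$$

Fix a smooth probability density $\chi$ supported in $(T,T+t/4)$, and set
$$U=\int\chi(a)\,\tilde u_a\,da .$$
This function is smooth, centered and 1-Lipschitz, and lies in the domain of $\mathrm L$. By (22) and the triangle inequality,
$$\int_J\big(\|\nabla(u_s-U)\|+\|\nabla(v_s-U)\|\big)ds\le C\sqrt\delta .\tag{23}$$
Since $1-\Gamma(U)\le q_s+2|\nabla(u_s-U)|$, averaging over $s\in J$ gives $\|1-\Gamma(U)\|\le C\sqrt\delta$.

Now center (14) and integrate against $\chi$. Since $\int\chi'=0$,
$$\mathrm LU+U=-\int\chi'(a)(\tilde u_a-U)\,da-\int\chi(a)\,k_a\,\widetilde{h_aq_a}\,da .$$
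By (10), (22) and (23), $\|\mathrm LU+U\|\le C\sqrt\delta$. Thus (11) holds with $\varepsilon=C\sqrt\delta$.

*Step 2: the chaos condition.* By (21), there is $(a,b)\in J^2$ with $a\ge T+t/4$ and $\int w_{a,b}q_a\,d\mu\le C\delta$. Multiply (15) by $w_{a,b}$ and integrate. By symmetry of the semigroup,
$$\int_T^a\int W_s\,Q(u_s)\,d\mu\,ds\le C\delta,\qquad W_s=\varphi(h_s)P_{a-s}w_{a,b}.$$
Jensen's inequality gives $(P_{a-s}w_{a,b})^{-6}\le P_{a-s}(w_{a,b}^{-6})$. Hence $\int W_s^{-3}d\mu\le C$, by (17), (18) and the Cauchy–Schwarz inequality.

Since $Q$ is a nonnegative quadratic form, $Q^{1/2}$ is a seminorm at each point. By (19),
$$\|Q(U)^{1/2}\|\le\int\chi(s)\,\|Q(u_s)^{1/2}\|\,ds\le C\sqrt\delta .$$

*Step 3: return to $f$.* By (23), there is $S\in J$ with
$$\|\nabla(u_S-U)\|\le C\sqrt\delta .\tag{24}$$
By Propositions 1 and 2, the distribution function of $\tilde u_S$ is uniformly within $C\sqrt\delta$ of $\Phi$.

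Choose $x$ with $\mu(\tilde u_S>x)\le\alpha\le\mu(\tilde u_S\ge x)$. By (6), $|x|\le C$. Let $f^*:M\to[0,1]$ have mean $\alpha$, and be equal to 1 on $\{\tilde u_S>x\}$ and to 0 on $\{\tilde u_S<x\}$.

We have $P_Sf=\Phi(k_S\tilde u_S+m)$ with $|m|\le C$ and $c\le k_S\le1$. Set $y=\Phi(k_Sx+m)$. The functions $f^*-f$ and $P_Sf-y$ have the same sign, and the first has mean zero. By (2) and Lemma 11,
$$\int|f^*-f|\,|P_Sf-y|\,d\mu=\int(f^*-f)P_Sf\,d\mu\le\delta_S(f,f)\le C\delta .$$
Moreover, $|P_Sf-y|\ge c\min(1,|\tilde u_S-x|)$. Splitting the integral at $|\tilde u_S-x|=\sqrt\delta$, we obtain
$$\int|f-1_{\{\tilde u_S>x\}}|\,d\mu\le\mu\big(|\tilde u_S-x|\le\sqrt\delta\big)+C\sqrt\delta\le C\sqrt\delta .$$

By Proposition 2, $\tilde u_S$ may be replaced by $U$ on the left-hand side. In particular, $\mu(U>x)=\alpha+O(\sqrt\delta)$. By Proposition 1, also $\mu(U>x_\alpha)=\alpha+O(\sqrt\delta)$. These two sets are nested, so $x$ may be replaced by $x_\alpha$.

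The same argument, with the second term of (23), applies to $g$ and the same function $U$. ∎

*Proof of Corollary 8.* The first assertion follows from Propositions 2 and 3.

For the second, (5) gives $\big\||\operatorname{Hess}U|_{HS}\big\|\le C\sqrt\delta$. Let $\xi$ be a standard Gaussian vector in $\mathbb R^n$. Apply (10) to $\langle\xi,\nabla U\rangle$, raise to the power $3/2$ and average over $\xi$. For a vector $v$ and a matrix $N$, we have $\mathbb E|\langle\xi,v\rangle|^{3/2}=c|v|^{3/2}$ and $\mathbb E|N\xi|^{3/2}\le|N|_{HS}^{3/2}$. Therefore
$$\|\nabla U-e_0\|\le C\sqrt\delta,\qquad e_0=\int\nabla U\,d\mu .$$
By (11), $0\le1-|e_0|\le C\sqrt\delta$. Hence $\|\nabla U-e\|\le C\sqrt\delta$ for some unit vector $e$, and Proposition 2 applies to $G=\langle e,x-\bar x\rangle$. ∎

*Proof of Theorem 9.* By Lemma 12, $\delta_1(1_A,1_A)\le\delta$. Apply Theorem 7 and Corollary 8 with $t=1$. ∎

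*Proof of Theorem 10.* Expanding the square gives, for every $s>0$,
$$2\eta_s=\delta_s(1_A,1_A)+\|P_{s/2}(1_H-1_A)\|_2^2 .\tag{25}$$
This proves the upper bound.

For a half-space with unit normal $e$,
$$P_s1_{\{\langle e,\cdot\rangle>y\}}=\Phi\big(k_s\langle e,\cdot\rangle-y/\sigma_s\big).\tag{26}$$
Subtract from $P_s1_H$ its value on $\partial H$. This shows that $\eta_s$ is comparable to
$$\int_{A\triangle H}\min\big(1,d(x,\partial H)\big)\,d\mu,$$
with constants depending only on $\alpha$ and, locally uniformly, on $s>0$.

Let $\delta>\delta_t(1_A,1_A)$. It suffices to show that $\eta_{2S+2}\le C\delta$ for some $S\in J$, and we may assume that $\delta$ is small.

Run the preceding proofs with $f=g=1_A$. By (24), the proof of Corollary 8 and (10), we have $\|\tilde u_S-\langle e,\cdot\rangle\|\le C\sqrt\delta$. By (26), there is then a half-space $H_0$ with $\|P_S(1_A-1_{H_0})\|\le C\sqrt\delta$. By (8),
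$$\|P_{S+1}(1_A-1_{H_0})\|_2\le C\sqrt\delta .$$

Projecting onto constant and linear functions shows that the measures of $A$ and $H_0$ differ by at most $C\sqrt\delta$, and so do $\int_Ax\,d\mu$ and $\int_{H_0}x\,d\mu$. The normals and thresholds of $H$ and $H_0$ therefore differ by at most $C\sqrt\delta$. By (26), the last display also holds with $H$ in place of $H_0$.

Finally, Lemma 11 gives $\delta_{2S+2}(1_A,1_A)\le C\delta$. By (25), $\eta_{2S+2}\le C\delta$. ∎

## 7. Guiding functions

We conclude with the formulation of Mai and Ohta [17]. A *guiding function* of a set $A$ of measure $\alpha$ is a 1-Lipschitz function $u$ maximizing $\int(1_A-\alpha)u\,d\mu$. As in [17], the argument goes through the needle decomposition. The needles are aligned here by comparing the $\mathrm L^2$-norms of their densities.

**Theorem 13.** *Let $A$ be as in Theorem 9, let $u$ be a guiding function, and let $y$ satisfy $\mu(u>y)=\alpha$. Then $\mu(A\triangle\{u>y\})\le C(\alpha)\sqrt\delta$.*

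*Proof.* We use the following result of Klartag [13, Theorems 1.2 and 1.5]. Almost every point of $M$ lies on exactly one transport ray, that is, a maximal geodesic along which $u$ increases at unit speed. The corresponding disintegration $\mu=\int\mu_\omega\,d\nu(\omega)$ into probability measures satisfies $\mu_\omega(A)=\alpha$. In the coordinate $u$, the measure $\mu_\omega$ has a density $p_\omega$ with $(\log p_\omega)''\le-1$ on an interval.

By Fatou's lemma, $\mu_\omega^+(A)\le I(\alpha)+\delta_\omega$ for a measurable function $\delta_\omega\ge0$ with $\int\delta_\omega\,d\nu\le\delta$.

*Step 1: the set on one needle.* The monotone map from $\gamma$ to $\mu_\omega$ is 1-Lipschitz. By Theorem 9 on the Gaussian line, $A$ is within $C\sqrt{\delta_\omega}$, in $\mu_\omega$-measure, of a half-line of measure $\alpha$.

By Kantorovich duality, $\alpha1_{A^c}\mu$ is transported to $(1-\alpha)1_A\mu$ along the rays, in the direction of increasing $u$. Thus, for almost every $\omega$ and all $x$,
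$$\mu_\omega(A\cap\{u>x\})\ge\alpha\,\mu_\omega(u>x).$$
This rules out the left half-line when $\delta_\omega$ is small. Let $p=\int p_\omega\,d\nu$ be the density of $u$. With norms now taken with respect to Lebesgue measure,
$$\mu(A\triangle\{u>y\})\le C\sqrt\delta+\int\|p_\omega-p\|_1\,d\nu .\tag{27}$$

*Step 2: the density of one needle.* Half-lines are isoperimetric for log-concave measures on the line [5]. So there is a point $s$, with mass $\alpha'\in\{\alpha,1-\alpha\}$ to its left, such that $p_\omega(s)\le I(\alpha)+\delta_\omega$.

By the bound on $(\log p_\omega)''$, we have $p_\omega\le Z\varphi(\cdot-m_\omega)$ for some $Z$ and $m_\omega$, with equality at $s$. With $z=\Phi(s-m_\omega)$, this gives
$$Zz\ge\alpha',\qquad Z(1-z)\ge1-\alpha',\qquad ZI(z)\le I(\alpha')+\delta_\omega .$$
The function $I(z)/z$ has negative derivative and tends to infinity at 0, and symmetrically for $I(z)/(1-z)$. If $\delta_\omega\le1$, it follows that $z$ stays away from 0 and 1 and that $|z-\alpha'|\le C\delta_\omega$. Hence $Z\le1+C\delta_\omega$, and so
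$$\|p_\omega-\varphi(\cdot-m_\omega)\|_1\le C\delta_\omega,\qquad\|p_\omega\|_2^2\le\|\varphi\|_2^2+C\delta_\omega .\tag{28}$$
The second bound also holds if $\delta_\omega>1$, since log-concavity gives $p_\omega\le p_\omega(s)/\min(\alpha,1-\alpha)$.

*Step 3: alignment.* Let $G$ be the distribution function of $u$. By (1), $p\ge I(G)$ almost everywhere, so that $\|p\|_2^2\ge\int_0^1I=\|\varphi\|_2^2$. By (28),
$$\iint\|p_\omega-p_{\omega'}\|_2^2\,d\nu\,d\nu=2\int\|p_\omega\|_2^2\,d\nu-2\|p\|_2^2\le C\delta .$$

For two translates of $\varphi$, the $\mathrm L^1$ and $\mathrm L^2$ distances are comparable. When $\delta_\omega\le1$, we have $p_\omega\le C$, so (28) also gives $\|p_\omega-\varphi(\cdot-m_\omega)\|_2\le C\sqrt{\delta_\omega}$. Consequently,
$$\|p_\omega-p_{\omega'}\|_1\le C\big(\|p_\omega-p_{\omega'}\|_2+\sqrt{\delta_\omega}+\sqrt{\delta_{\omega'}}\big),$$
a bound which is trivial if one of the two deficits exceeds 1. Integrating it yields $\int\|p_\omega-p\|_1\,d\nu\le C\sqrt\delta$. Together with (27), this proves the theorem. ∎
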